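# The Tracy–Widom law of the cusp: individual eigenvalues and a 2×2 Riemann–Hilbert problem for the Pearcey process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limit law of an eigenvalue with prescribed index at a cusp of the spectrum, and we prove that it is universal for complex Wigner-type matrices. The law is governed by a $2\times2$ Riemann–Hilbert problem, whereas a Pearcey gap probability leads to a problem of size at least $3\times3$. We express it in closed form through a solution of the second member of the Jimbo–Miwa Painlevé II hierarchy. Like the Hastings–McLeod solution, this solution has no real poles and is characterized by its asymptotics. The same results hold for the joint laws of several eigenvalues and for all gap probabilities.

## 1 Introduction and description of results

The Tracy–Widom distribution [TW1]
$$F_2(s)=\exp\Big(-\int_s^\infty(x-s)q(x)^2dx\Big),\qquad q''=2q^3+xq,\qquad q\sim\mathrm{Ai}\ \ (x\to+\infty),\tag{1.1}$$
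is the limit law of the largest eigenvalue of a complex Hermitian random matrix. The formula is complete because the boundary condition selects a single solution, which has no real poles [HM]. In the bulk, an eigenvalue with prescribed index is asymptotically Gaussian [Gu, TV].

Besides edges, the density of states of a Wigner-type matrix can have only one other kind of singularity, the cubic root cusp [AEK]. There the correlation functions converge to those of the Pearcey process [BH, TW2], with kernel
$$K_P(x,y)=\frac1{(2\pi i)^2}\Big(\int_{\gamma_L}-\int_{\gamma_R}\Big)d\mu\int_{i\mathbb R}d\lambda\,\frac{e^{\Theta(\mu)-\Theta(\lambda)+x\mu-y\lambda}}{\lambda-\mu},\qquad\Theta(\lambda)=\frac{\lambda^4}4-\frac{\tau\lambda^2}2.\tag{1.2}$$
Here $\gamma_R$ consists of the rays $\{se^{\pm i\pi/6}:s\ge1\}$ joined by a vertical segment, and $\gamma_L$ is its mirror image in $i\mathbb R$. All three contours are oriented upwards, and $\gamma:=\gamma_L\cup\gamma_R$. The universality of (1.2) was proved by Erdős, Krüger and Schröder [EKS2]; see also [CP, EHR].

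These results do not give the law of any individual eigenvalue. At an edge one counts from the last particle, so that (1.1) is a gap probability. At a cusp there are infinitely many particles on both sides, and convergence in bounded windows does not say which particle carries which index. For a prescribed index, [EKS2] gives the bound $N^{-3/4+\epsilon}$ on the fluctuations.

The integrable theory has likewise been developed for bounded intervals. Differential equations for the gap probability appear in [TW2, AOvM]. Bertola and Cafasso [BC] associated to $m$ intervals a Riemann–Hilbert problem (RHP) of size $2m+1$ on the contours of (1.2), and proved the factorization into two Airy determinants as $\tau\to+\infty$. From their RHP, Chouteau [Ch] derived coupled vector equations for the generating function of the occupancy numbers. Hamiltonian systems were obtained in [DXZ, CM]. These works construct particular solutions, and we know of no uniqueness theorem for them.

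In this paper we obtain the counterpart of (1.1) at a cusp. Let $E_1\le\dots\le E_N$ be the eigenvalues of a complex Wigner-type matrix with a cusp at $e_N$, under the hypotheses of [EKS2]. Theorem 4.1 gives an explicit index $n_N$ and a scale $\kappa_N\asymp1$ such that
$$\big(\kappa_NN^{3/4}(E_{n_N+j}-e_N)\big)_{j\in\mathbb Z}\Longrightarrow(\xi_j)_{j\in\mathbb Z},$$
where the limit depends only on $\tau$. By Theorems 2.1 and 3.1,
$$\mathbb P(\xi_j\le x)=\frac1{2\pi i}\oint_{|z|=2}\exp\Big(-\frac14\int_\tau^\infty(t-\tau)\big[t\,qr-q'r'+q^2r^2\big](x,t;z)\,dt\Big)\frac{dz}{z^j(z-1)}.\tag{1.3}$$
The prime denotes $\partial_x$, and the scalar functions $q,r$ solve
$$q'''-6qrq'-\tau q'+xq=0,\qquad r'''-6qrr'-\tau r'-xr=0,$$
$$\partial_\tau q=-\tfrac12q''+q^2r,\qquad\partial_\tau r=\tfrac12r''-qr^2.$$
They form the only solution which behaves as $\tau\to+\infty$, in the sense of (3.3), like the Pearcey integrals
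$$q^{\circ}=\Big((1-z)\int_{\gamma_R}+(1-z^{-1})\int_{\gamma_L}\Big)e^{\Theta(\mu)+x\mu}\frac{d\mu}{2\pi i},\qquad r^{\circ}=\int_{i\mathbb R}e^{-\Theta(\lambda)-x\lambda}\frac{d\lambda}{2\pi i}.$$
This solution is regular for all real $x,\tau$ whenever $z\notin(-\infty,0]$. Theorem 3.1 also covers joint laws and gap probabilities.

The starting point is to give *different* constant weights to $\gamma_L$ and $\gamma_R$ in the RHP of [BC]. We show that this corresponds exactly to a test function with different limits at $\pm\infty$, and such a function detects the index. It may have a single jump, and then the RHP has size two.

Section 2 constructs the limit, Section 3 proves (1.3), and Section 4 proves universality. A comparison estimate is deferred to Appendix A.

## 2 The labelled Pearcey process and its Fredholm determinant

Fix $x_1<\dots<x_k$. Let $\varphi$ be the step function equal to $\varphi_l\in\mathbb C$ on $(x_l,x_{l+1}]$, where $x_0=-\infty$, $x_{k+1}=+\infty$ and $\varphi_0\varphi_k\ne0$. For $1\le l\le k$ put
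$$c_l=\varphi_l-\varphi_{l-1},\qquad s_l(\mu)=\begin{cases}c_l/\varphi_k,&\mu\in\gamma_R,\\-c_l/\varphi_0,&\mu\in\gamma_L.\end{cases}$$

**Definition 2.1.** For $\mu\in\gamma$ and $\lambda\in i\mathbb R$ consider the Hilbert–Schmidt kernels
$$\mathcal F(\mu,\lambda)=\frac{e^{(\Theta(\mu)-\Theta(\lambda))/2}}{2\pi i(\mu-\lambda)},\qquad\mathcal G(\lambda,\mu)=\mathcal F(\mu,\lambda)\sum_{l=1}^ks_l(\mu)e^{x_l(\mu-\lambda)}.$$
They act by contour integration. We set $D[\varphi]:=\det(\mathrm{Id}-\mathcal G\mathcal F)_{L^2(i\mathbb R)}$.

### 2.1 An identity at finite $N$

Let $u\in\mathbb R$, $v>0$, and let $a_1,\dots,a_N$ be real with $|a_j|>1$. Denote by $n$ the number of negative $a_j$, and by $y_1\le\dots\le y_N$ the eigenvalues of
$$v\,\mathrm{diag}(a_j)-u+\sqrt v\,\mathrm{GUE},\qquad\mathbb E|\mathrm{GUE}_{ij}|^2=1.\tag{2.1}$$
Define $D_N[\varphi]$ as in Definition 2.1, with $\Theta$ replaced by
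$$\Theta_N(\lambda)=u\lambda-\frac{v\lambda^2}2-\sum_j\log\Big(1-\frac\lambda{a_j}\Big).$$

**Proposition 2.1.** *We have $\ \mathbb E\prod_i\varphi(y_i)=\varphi_0^{\,n}\varphi_k^{\,N-n}D_N[\varphi]$.*

**Proof.** By continuity we may take the $a_j$ distinct. The eigenvalue density is then proportional to $\Delta(y)\det[e^{a_jy_i}]\prod_ie^{-(y_i+u)^2/2v}$, with $\Delta$ the Vandermonde determinant [BH, Jo]. Put $\varrho_j=\operatorname{res}_{a_j}e^{\Theta_N}$ and
$$w_j(y)=\varrho_je^{a_jy},\qquad P_m(y)=\int_{i\mathbb R}\frac{e^{-\Theta_N(\lambda)-y\lambda}}{\lambda-a_m}\frac{d\lambda}{2\pi i}.$$
Each $P_m$ is $e^{-(y+u)^2/2v}$ times a polynomial of degree less than $N$. By Fourier inversion, $\int P_me^{\lambda y}dy=e^{-\Theta_N(\lambda)}/(\lambda-a_m)$ for all complex $\lambda$, so that $\int w_jP_m=\delta_{jm}$. Andréief's identity gives
$$\mathbb E\prod_i\varphi(y_i)=\det\Big[\int\varphi\,w_jP_m\,dy\Big]_{j,m=1}^N.\tag{2.2}$$

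Let $\psi_j=\varphi_0$ if $a_j<0$, and $\psi_j=\varphi_k$ if $a_j>0$. Then $(\varphi-\psi_j)e^{a_jy}$ is integrable, and for $\lambda\in i\mathbb R$
$$\int(\varphi(y)-\psi_j)e^{(a_j-\lambda)y}dy=-\frac{\sum_lc_le^{x_l(a_j-\lambda)}}{a_j-\lambda}.$$
Hence
$$\frac1{\psi_j}\int\varphi\,w_jP_m\,dy=\delta_{jm}+\int_{i\mathbb R}A_jB_m\,d\lambda,$$
where
$$B_j(\lambda)=\frac{e^{-\Theta_N(\lambda)/2}}{a_j-\lambda},\qquad A_j(\lambda)=\frac{\varrho_jB_j(\lambda)}{2\pi i\,\psi_j}\sum_lc_le^{x_l(a_j-\lambda)}.$$

Now evaluate the $\mu$-integral in $\mathcal G\mathcal F$ by residues. The contour $\gamma_L$ encloses the negative $a_j$ counterclockwise, and $\gamma_R$ encloses the positive ones clockwise. Thus $\mathcal G\mathcal F(\lambda,\lambda')=-\sum_jA_j(\lambda)B_j(\lambda')$, and $D_N=\det[\delta_{jm}+\int A_jB_m]$. **Q.E.D.**

The next lemma will give the solvability of our RHP. Its proof uses the classical device of counting the sign changes of a rotating real part, as in [Sch].

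**Lemma 2.1.** *We have $D_N[\varphi]\ne0$ whenever*
$$\varphi_l\neq0\ \text{ for all } l,\qquad\sum_{l=1}^k\big|\arg(\varphi_l/\varphi_{l-1})\big|<\pi.\tag{2.3}$$

**Proof.** The domain (2.3) is open and connected, and $D_N=1$ for constant $\varphi$. By Hurwitz's theorem we may therefore assume the $a_j$ distinct.

Suppose that (2.2) vanishes. Then there is a complex polynomial $p\neq0$ of degree less than $N$ such that $\varphi p\,e^{-(y+u)^2/2v}$ is orthogonal to every $e^{a_jy}$. These exponentials form a real Chebyshev system. Hence $\Re(e^{i\theta}\varphi p)$ changes sign at least $N$ times for almost every $\theta$.

Let $\theta$ be uniform in $[0,2\pi)$. The expected number of zeros of $\Re(e^{i\theta}\varphi_lp)$ in $(x_l,x_{l+1})$ does not depend on $\varphi_l$. The expected total over all the intervals is therefore at most $N-1-\#\{l:p(x_l)=0\}$. At a point $x_l$ with $p(x_l)\ne0$, a sign change has probability $|\arg(\varphi_l/\varphi_{l-1})|/\pi$. So the expected number of sign changes is less than $N$, a contradiction. **Q.E.D.**

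### 2.2 The limit

**Theorem 2.1.** *Put $p_i=\sum_ja_j^{-i}$, and suppose that, as $N\to\infty$,*
$$a_{\min}:=\min_j|a_j|\to\infty,\qquad u+p_1\to0,\qquad v-p_2\to\tau,\qquad p_3\to0,\qquad p_4\to1.\tag{2.4}$$
*Then $(y_{n+j})_{j\in\mathbb Z}$ converges in finite-dimensional distributions to an increasing enumeration $(\xi_j)_{j\in\mathbb Z}$ of the Pearcey process. Its law is determined by*
$$\mathbb E\Big[\prod_{j\le0}\frac{\varphi(\xi_j)}{\varphi_0}\prod_{j\ge1}\frac{\varphi(\xi_j)}{\varphi_k}\Big]=D[\varphi].\tag{2.5}$$
*Moreover $D[\varphi]\ne0$ if (2.3) holds or if all $\varphi_l\ge0$.*

**Proof.** Write
$$\Theta_N(\lambda)=(u+p_1)\lambda-(v-p_2)\frac{\lambda^2}2+\sum_jL(\lambda/a_j),\qquad L(w)=\int_0^w\frac{s^2ds}{1-s}.$$
Since $\sum|a_j|^{-5}\le p_4/a_{\min}\to0$, we have $\Theta_N\to\Theta$ locally uniformly.

On the rays of $\gamma$ and on $i\mathbb R$, the cube of $w=\lambda/a_j$ is purely imaginary. Therefore
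$$\Re\big(wL'(w)\big)=\Re\frac{w^3}{1-w}=-\frac{|w|^2\,\Re(w^2)}{|1-w|^2}.$$
Here $\Re(w^2)=|w|^2/2$ on the rays of $\gamma$, and $\Re(w^2)=-|w|^2$ on $i\mathbb R$. Integrating radially, we get
$$\pm\Re\sum_jL(\lambda/a_j)\le-\frac{p_4|\lambda|^4}{8(1+|\lambda|/a_{\min})^2},$$
with the upper sign on the rays of $\gamma$ and the lower sign on $i\mathbb R$. Thus $|e^{\pm\Theta_N}|\le Ce^{-|\lambda|^2}$ on the respective contours for large $N$.

By dominated convergence, $\mathcal F$ and $\mathcal G$ converge in Hilbert–Schmidt norm. So $D_N[\varphi]\to D[\varphi]$, locally uniformly in the $\varphi_l$. The correlation kernel $\sum_jw_j(x)P_j(y)$ equals (1.2) with $\Theta_N$ in place of $\Theta$, again by residues. It therefore converges to $K_P$ locally uniformly.

Let $\mathcal N_N(x)=\#\{i:y_i\le x\}-n$. For $\varphi(y)=\prod_lz_l^{\mathbf 1(y\le x_l)}$, Proposition 2.1 reads $\mathbb E\prod_lz_l^{\mathcal N_N(x_l)}=D_N[\varphi]$. By Lévy's continuity theorem the integers $\mathcal N_N(x_l)$ converge jointly in law. Since $y_{n+j}\le x$ if and only if $\mathcal N_N(x)\ge j$, the joint distribution functions of the $y_{n+j}$ converge. (We put $y_i=-\infty$ for $i<1$ and $y_i=+\infty$ for $i>N$.)

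To prove tightness, let $M$ be the number of eigenvalues in $(0,x]$. By Lemma 2.1 with values $(1,z,1)$, the zeros $\zeta$ of the polynomial $\mathbb Ez^M$ satisfy $\Re\zeta\le0$. The numbers $w=(1-\zeta)^{-1}$ then satisfy $|w|^2\le\Re w$, whence
$$\operatorname{Var}M=\sum(w-w^2)\le2\sum w=2\,\mathbb EM.$$
Also $\mathbb EM\to\int_0^xK_P(y,y)dy$. This integral grows like $x^{4/3}$, by the asymptotics for $(-x,x)$ in [DXZ] and the evenness of $K_P(y,y)$. Since $\mathcal N_N(0)$ is tight, Chebyshev's inequality gives $\lim_{x\to\infty}\lim_N\mathbb P(\mathcal N_N(x)\ge j)=1$. The same argument applies as $x\to-\infty$.

So the limit $(\xi_j)$ exists. Tightness of $\mathcal N_N(x)$ gives $\xi_j\to\pm\infty$ as $j\to\pm\infty$, and the convergence of the kernels identifies $\{\xi_j\}$ as the Pearcey process.

The variable $\varphi_0^{-n}\varphi_k^{n-N}\prod\varphi(y_i)$ is a fixed function of the $\mathcal N_N(x_l)$. It is bounded in $L^2$, by Proposition 2.1 applied to $|\varphi|^2$. This proves (2.5).

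Under (2.3), $D[\varphi]\ne0$ by Lemma 2.1 and Hurwitz's theorem. If all $\varphi_l\ge0$, it suffices by (2.5) to show that $[x_1,x_k]$ is empty with positive probability. That probability is $D$ for the values $(1,0,1)$. As a function of $x_k$ it is entire, nonnegative and nonincreasing on $[x_1,\infty)$, and equal to $1$ at $x_1$. Hence it has no zero there. **Q.E.D.**

Put $\mathcal N(x)=\max\{j:\xi_j\le x\}$. For $k=1$ and values $(z,1)$, formula (2.5) says that $D=\mathbb Ez^{\mathcal N(x)}$. Therefore
$$\mathbb P(\xi_j\le x)=\mathbb P(\mathcal N(x)\ge j)=\frac1{2\pi i}\oint_{|z|=2}\frac{D\,dz}{z^j(z-1)}.\tag{2.6}$$

## 3 The Riemann–Hilbert problem and the Tracy–Widom formula

In this section the values $\varphi_l$ are fixed, $X=\mathrm{diag}(x_1,\dots,x_k)$, and a prime denotes $\partial=\sum_l\partial_{x_l}$. We consider a row vector $q$ and a column vector $r$ of length $k$, subject to
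$$q'''-3q'rq-3qrq'-\tau q'+qX=0,\qquad r'''-3r'qr-3rqr'-\tau r'-Xr=0,\tag{3.1}$$
$$\partial_\tau q=-\tfrac12q''+qrq,\qquad\partial_\tau r=\tfrac12r''-rqr.\tag{3.2}$$
For $\varphi_0=\varphi_k$ these are, up to normalization, the equations of [Ch]. Their linear parts are solved by
$$q_l^\circ=\int_\gamma s_l(\mu)e^{\Theta(\mu)+x_l\mu}\frac{d\mu}{2\pi i},\qquad r_l^\circ=\int_{i\mathbb R}e^{-\Theta(\lambda)-x_l\lambda}\frac{d\lambda}{2\pi i}.$$

**Theorem 3.1.** *Assume that (2.3) holds or that all $\varphi_l\ge0$. Then (3.1)–(3.2) has exactly one smooth solution on $\{x_1<\dots<x_k\}\times\mathbb R$ such that, for each $x$ and for $j=0,1,2$,*
$$e^{\tau^2/4}\,|\partial^j(q-q^\circ)|+|\partial^j(r-r^\circ)|=O(e^{-\tau^2/5}),\qquad\tau\to+\infty.\tag{3.3}$$
*It satisfies $\partial^2\log D=-qr$, and*
$$D[\varphi]=\exp\Big(-\frac14\int_\tau^\infty(t-\tau)\big[t\,qr-q'r'+(qr)^2\big](x,t)\,dt\Big).\tag{3.4}$$

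Formula (1.3) follows from (2.6) and (3.4), since the values $(z,1)$ satisfy (2.3) at every point of the circle except $z=-2$. The values $(1,0,1,\dots,0,1)$ give the gap probabilities.

### 3.1 The Riemann–Hilbert problem

We index $(k+1)\times(k+1)$ matrices by $0,\dots,k$. We write $\mathsf E_{ij}$ for the matrix units, $\vec e_i$ for the basis vectors, and $P=\mathsf E_{00}$.

**Definition 3.1.** The matrix $\Gamma(\lambda)$ is analytic off $\gamma\cup i\mathbb R$ and tends to $\mathbf 1$ at infinity. Its left and right boundary values satisfy $\Gamma_+=\Gamma_-J$, where
$$J=\mathbf 1+\sum_ls_le^{\Theta+x_l\lambda}\mathsf E_{0l}\ \text{ on }\gamma,\qquad J=\mathbf 1-\sum_le^{-\Theta-x_l\lambda}\mathsf E_{l0}\ \text{ on }i\mathbb R.$$

We have $J=\mathbf 1-2\pi i\vec f\vec g^{\,T}$, with
$$\vec f=e^{\Theta/2}\vec e_0,\qquad\vec g=-\frac{e^{\Theta/2}}{2\pi i}\sum_ls_le^{x_l\lambda}\vec e_l\qquad\text{on }\gamma,$$
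$$\vec f=e^{-\Theta/2}\sum_le^{-x_l\lambda}\vec e_l,\qquad\vec g=\frac{e^{-\Theta/2}}{2\pi i}\vec e_0\qquad\text{on }i\mathbb R.$$
The integrable kernel $K(\lambda,\mu)=\vec f^{\,T}(\lambda)\vec g(\mu)/(\lambda-\mu)$ has zero diagonal blocks and off-diagonal blocks $\mathcal F,\mathcal G$. Its regularized determinant $\det_2(\mathrm{Id}-K)$ thus equals $D$, which is nonzero by Theorem 2.1.

By the theory of [IIKS], the RHP has a unique solution, analytic in $x,\tau$, with $\det\Gamma=1$. In terms of $\vec F=(\mathrm{Id}-K)^{-1}\vec f$ and $\vec G=(\mathrm{Id}-K^T)^{-1}\vec g$,
$$\Gamma(\lambda)=\mathbf 1-\int\frac{\vec F\vec g^{\,T}d\mu}{\mu-\lambda},\qquad\Gamma^{-1}(\lambda)=\mathbf 1+\int\frac{\vec f\,\vec G^Td\mu}{\mu-\lambda}.\tag{3.5}$$
Expand $\Gamma\sim\mathbf 1+\sum_{j\ge1}\Gamma_j\lambda^{-j}$, and define
$$q_l=-(\Gamma_1)_{0l},\qquad r_l=(\Gamma_1)_{l0}.$$

The derivatives of $K$ have finite rank and zero trace:
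$$\partial K=\vec f^{\,T}(\lambda)(P-\mathbf 1)\vec g(\mu),\qquad\partial_\tau K=-\tfrac12(\lambda+\mu)\vec f^{\,T}(\lambda)(P-\tfrac12\mathbf 1)\vec g(\mu).$$
Insert them in $d\log D=-\mathrm{Tr}((\mathrm{Id}-K)^{-1}dK)$ and use (3.5). The multiples of $\mathbf 1$ drop out because $\det\Gamma=1$, and we obtain
$$\partial\log D=-\mathrm{Tr}(P\Gamma_1),\qquad\partial_\tau\log D=\tfrac12\mathrm{Tr}\big(P(2\Gamma_2-\Gamma_1^2)\big).\tag{3.6}$$

### 3.2 The Lax system

Let $\widehat X=\mathrm{diag}(0,X)$ and $\Pi=\Gamma P\Gamma^{-1}\sim P+\sum_{j\ge1}\Pi_j\lambda^{-j}$. The matrix $\Psi=\Gamma e^{\Theta P-\lambda\widehat X}$ has constant jumps, so its logarithmic derivatives are polynomials in $\lambda$. Writing $(\cdot)_-$ for the part with negative powers, we get
$$\partial\Gamma\,\Gamma^{-1}=-(\lambda\Pi)_-,\qquad\partial_\tau\Gamma\,\Gamma^{-1}=\tfrac12(\lambda^2\Pi)_-,\qquad\partial_\lambda\Gamma\,\Gamma^{-1}=-\big((\lambda^3-\tau\lambda)\Pi-\Gamma\widehat X\Gamma^{-1}\big)_-.\tag{3.7}$$

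The first identity gives $\Pi'=[\lambda P+\Pi_1,\Pi]$. Write $\Pi_j=\begin{pmatrix}\alpha_j&\beta_j\\\zeta_j&\delta_j\end{pmatrix}$ in blocks of sizes $1$ and $k$. Together with $\Pi^2=\Pi$, this yields
$$\beta_{j+1}=\beta_j'-q\delta_j+\alpha_jq,\qquad\zeta_{j+1}=-\zeta_j'+r\alpha_j-\delta_jr,$$
$$\alpha_j=-\sum_{0<i<j}(\alpha_i\alpha_{j-i}+\beta_i\zeta_{j-i}),\qquad\delta_j=\sum_{0<i<j}(\zeta_i\beta_{j-i}+\delta_i\delta_{j-i}).$$
Starting from $\Pi_1=[\Gamma_1,P]$, we find
$$\Pi_1=\begin{pmatrix}0&q\\r&0\end{pmatrix},\qquad\Pi_2=\begin{pmatrix}-qr&q'\\-r'&rq\end{pmatrix},\qquad\Pi_3=\begin{pmatrix}qr'-q'r&q''-2qrq\\r''-2rqr&rq'-r'q\end{pmatrix},$$
$$\beta_4=q'''-3q'rq-3qrq',\qquad\zeta_4=-r'''+3r'qr+3rqr',\qquad\alpha_4=q'r'-(qr)^2-\mathrm{Tr}(\Pi_1\Pi_3).$$

Since $\partial_\lambda\Gamma=O(\lambda^{-2})$, the third identity in (3.7) gives
$$\Pi_4-\tau\Pi_2=[\Gamma_1,\widehat X].$$
The off-diagonal blocks of this equation are (3.1). Its $00$ entry is the first integral $\alpha_4=-\tau qr$.

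The second identity in (3.7) gives $\partial_\tau\Gamma_1=\frac12\Pi_3$, whose off-diagonal blocks are (3.2). It also gives $\partial_\tau\Gamma_2=\frac12(\Pi_4+\Pi_3\Gamma_1)$. Differentiating (3.6), we obtain $\partial^2\log D=\alpha_2=-qr$ and
$$\partial_\tau^2\log D=\tfrac12\alpha_4+\tfrac14\mathrm{Tr}(\Pi_1\Pi_3)=-\tfrac14\big[\tau qr-q'r'+(qr)^2\big].\tag{3.8}$$

**Remark 3.1.** For $k=1$, the matrix $\partial_\lambda\Psi\,\Psi^{-1}$ is a $2\times2$ polynomial of degree three. Degree two gives the Jimbo–Miwa form of Painlevé II, so (3.1) is the next member of that hierarchy; see [Ko] for its relation to degenerate Garnier systems. For every $k$, the formulas above show that $g=\log D$ solves $\partial^4g+6(\partial^2g)^2-4\tau\partial^2g+12\partial_\tau^2g=0$, the first of the three equations given in [BC] for the gap probability.

### 3.3 Behavior for $\tau\to+\infty$

Deform $\gamma$ to the two branches of the hyperbola $\mu^2=\tau+is$, $s\in\mathbb R$. This changes neither $D$ nor $\Gamma_1$. On the new contour,
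$$\Theta=-\frac{\tau^2+s^2}4,\qquad|\Re\mu|\ge\sqrt\tau,\qquad|\mu|\le\sqrt\tau+\sqrt{|s|}.$$
For $x$ in a compact subset of $\mathbb C^k$ it follows that
$$\int_\gamma|e^{\Theta+x_l\mu}d\mu|=O(\varepsilon),\qquad\int_{i\mathbb R}|e^{-\Theta-x_l\lambda}d\lambda|=O(1),\qquad\varepsilon:=e^{-\tau^2/4+C\sqrt\tau}.$$
In the same way $\|\mathcal G\|_2\|\mathcal F\|_2=O(\varepsilon)$, so $D=1+O(\varepsilon)$.

The columns of $\Gamma$ satisfy
$$\Gamma_{\bullet l}(\lambda)=\vec e_l+\int_\gamma\frac{s_le^{\Theta+x_l\mu}\,\Gamma_{\bullet0}(\mu)}{\mu-\lambda}\frac{d\mu}{2\pi i},\qquad\Gamma_{\bullet0}(\mu)=\vec e_0-\sum_l\int_{i\mathbb R}\frac{e^{-\Theta-x_l\lambda}\,\Gamma_{\bullet l}(\lambda)}{\lambda-\mu}\frac{d\lambda}{2\pi i}.$$
In the supremum norms on $i\mathbb R$ and $\gamma$, the two integral operators have norms $O(\varepsilon)$ and $O(1)$. The Neumann series gives $\Gamma_{00}=1+O(\varepsilon)$ on $\gamma$, and $\Gamma_{lm}=\delta_{lm}+O(\varepsilon)$ on $i\mathbb R$ for $l,m\geq1$. Reading off $\Gamma_1$, we find
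$$q=q^\circ+O(\varepsilon^2),\qquad r=r^\circ+O(\varepsilon).$$
Cauchy's estimates in $x$ now give (3.3).

### 3.4 Conclusion of the proof of Theorem 3.1

We have constructed a global solution satisfying (3.3). The right side of (3.8) decays superexponentially, and the continuous branch of $\log D$ can be chosen to tend to $0$. The logarithms of the two sides of (3.4) thus differ by an affine function of $\tau$ that tends to zero. This proves (3.4).

For uniqueness, fix $x$ and put $Q=(q,q',q'')$ and $R=(r,r',r'')$. Apply $\partial$ and $\partial^2$ to (3.2), and eliminate the third and fourth derivatives by (3.1). The result is a closed system of ordinary differential equations,
$$\partial_\tau Q=-\tfrac\tau2\Lambda Q+L_1Q+C_1(Q,R,Q),\qquad\partial_\tau R=\tfrac\tau2\Lambda R+L_2R+C_2(R,Q,R).$$
Here $\Lambda=\mathrm{diag}(0,1,1)$, the $L_i$ are linear, the $C_i$ are trilinear, and none of them depends on $\tau$.

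Pass to the variables $(e^{\tau^2/4}Q,R)$. The unbounded coefficients become $\frac\tau2(1-\Lambda)$ and $\frac\tau2\Lambda$, both nonnegative for $\tau>0$. The cubic terms acquire the factor $e^{-\tau^2/4}$. Under (3.3) the new variables are $O(e^{C\sqrt\tau})$, so the cubic terms have bounded Lipschitz constants.

Consequently the difference $\Delta$ of two solutions satisfies $\partial_\tau|\Delta|^2\ge-C|\Delta|^2$ for large $\tau$. Since $\Delta=O(e^{-\tau^2/5})$, it vanishes for large $\tau$, and hence for all $\tau$. **Q.E.D.**

### 3.5 Exact separation and the transition to the Airy process

At a macroscopic gap, the number of eigenvalues on each side is asymptotically deterministic [BS, AEKS]. At a cusp, the variable $\mathcal N(0)$ measures the failure of this property.

**Corollary 3.1.** *As $\tau\to+\infty$,*
$$\mathbb P(\mathcal N(0)\ne0)\sim\frac{e^{-\tau^2/4}}{\sqrt2\,\pi\tau^2}.$$
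*Moreover $(3\tau)^{-1/6}\big(2(\tau/3)^{3/2}+\xi_0,\ 2(\tau/3)^{3/2}-\xi_1\big)$ converges to a pair of independent variables with law $F_2$.*

**Proof.** For $|z|=1$, Section 3.3 gives
$$\mathbb Ez^{\mathcal N(0)}=1-\mathrm{Tr}\,\mathcal G\mathcal F+O(\varepsilon^2)=1-(2-z-z^{-1})p+O(\varepsilon^2),$$
where, by Laplace's method at $\mu=\sqrt\tau$ and $\lambda=0$,
$$p=\frac1{(2\pi i)^2}\int_{\gamma_R}\int_{i\mathbb R}\frac{e^{\Theta(\mu)-\Theta(\lambda)}}{(\mu-\lambda)^2}d\lambda\,d\mu\sim\frac{e^{-\tau^2/4}}{\sqrt{4\pi\tau}\,\sqrt{2\pi\tau}\;\tau}.$$
The constant Laurent coefficient gives the first claim.

Put $a_\pm=\pm\big(2(\tau/3)^{3/2}-(3\tau)^{1/6}s_\pm\big)$. For large $\tau$, the event $\{\xi_0<a_-,\ \xi_1>a_+\}$ means that $[a_-,a_+]$ is empty and $\mathcal N(0)=0$. By [BC, Theorem 5.1], the probability that $[a_-,a_+]$ is empty tends to $F_2(s_-)F_2(s_+)$. **Q.E.D.**

## 4 Universality for Wigner-type matrices

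Let $H=\mathrm{diag}(d_i)+W$ be Hermitian, with $d_i$ deterministic and with independent centered entries $w_{ij}$, $i\le j$. Put $S_{ij}=\mathbb E|w_{ij}|^2$. For $\Im z>0$ the Dyson equation
$$-\frac1{m_i}=z-d_i+(Sm)_i\tag{4.1}$$
has a unique solution with all $\Im m_i>0$. The average $\langle m\rangle=N^{-1}\sum m_i$ is the Stieltjes transform of the self-consistent density $\rho$. We make the assumptions of [EKS2], with constants independent of $N$:

* **(A)** $|d_i|\le C$, and $\mathbb E|w_{ij}|^p\le C_pN^{-p/2}$ for every $p$.
* **(B)** $\mathbb Ew_{ii}^2\ge c/N$, and for $i\ne j$ the covariance matrix of $(\Re w_{ij},\Im w_{ij})$ is at least $c/N$.
* **(C)** $|m_i(z)|\le C$ for $|\Re z-e_N|<c$.
* **(D)** Either $e_N$ is the midpoint of a gap in $\operatorname{supp}\rho$ of length $O(N^{-3/4})$, or it is an interior point of $\operatorname{supp}\rho$ where $\rho$ has a local minimum of size $O(N^{-1/4})$, possibly zero.

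There are then $\kappa_N\asymp1$ and $\tau_N=O(1)$, unique up to $o(1)$, such that locally uniformly in $x$
$$\pi\rho\Big(e_N+\frac x{\kappa_NN^{3/4}}\Big)=\kappa_NN^{-1/4}\Big(\max\{\Im\lambda:\tau_N\lambda-\lambda^3=x\}+o(1)\Big).\tag{4.2}$$
These are the slope and the Pearcey parameter of [EKS2]. We recover (4.2) below.

**Theorem 4.1.** *Assume (A)–(D) and $\tau_N\to\tau$. Let $E_1\le\dots\le E_N$ be the eigenvalues of $H$, and put*
$$n_N=\#\{i:\Re m_i(e_N)<0\}.$$
*Then $\big(\kappa_NN^{3/4}(E_{n_N+j}-e_N)\big)_{j\in\mathbb Z}$ converges in finite-dimensional distributions to the sequence $(\xi_j)$ of Theorem 2.1.*

We write "w.o.p." for "with probability at least $1-N^{-p}$, for every $p$ and all large $N$". The proof uses four known results, whose constants depend only on those in the hypotheses.

* **(I)** [AEK] Under (A)–(C), $m$ extends to the real axis near $e_N$ and is uniformly $\frac13$-Hölder continuous up to it.
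* **(II)** [EKS1, §2] Assume only (A), and fix $\delta,\epsilon>0$. Then w.o.p. all eigenvalues lie within $\delta$ of $\operatorname{supp}\rho$, and $|\mathrm{Tr}(H-z)^{-1}-N\langle m(z)\rangle|\le N^\epsilon$ for all bounded $z$ at distance at least $2\delta$ from it.
* **(III)** [EKS2, isotropic local law] Under (A)–(D), let $z=E+i\eta_0$ with $E=e_N+O(N^{-3/4})$ and $\eta_0=N^{-3/4+\epsilon}$. For deterministic unit vectors $\mathbf x,\mathbf y$ and any $\epsilon'>0$, w.o.p.
$$\big|\mathbf x^*\big((H-z)^{-1}-\mathrm{diag}\,m(z)\big)\mathbf y\big|\le N^{\epsilon'}\sqrt{\Im\langle m(z)\rangle/(N\eta_0)}.$$
* **(IV)** [Bi] Let $\rho$ be the free convolution of a measure $\tilde\rho$ with the semicircle law of variance $t$. For real $E$, write $E+t\langle m(E)\rangle=\sigma+iY$. Then $E\mapsto\sigma$ is a homeomorphism of $\mathbb R$, and $Y=\pi t\rho(E)$ is the least $Y\ge0$ with $t\int\frac{d\tilde\rho(y)}{(y-\sigma)^2+Y^2}\le1$.

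We first treat Gaussian matrices by splitting off a GUE component of fixed size, as in [Jo, CP]. Choose a small constant $t>0$. By (B), a Gaussian $H$ can be written as
$$H=\tilde H+\sqrt{t/N}\,\mathrm{GUE},\qquad\tilde H=\mathrm{diag}(d_i)+\tilde W,$$
with independent summands. The variances of $\tilde W$ are $\tilde S_{ij}=S_{ij}-t/N\le(1-c)S_{ij}$. Let $\tilde m,\tilde\rho$ refer to $\tilde H$. Uniqueness in (4.1) gives
$$m(z)=\tilde m(\omega(z)),\qquad\omega(z)=z+t\langle m(z)\rangle.$$
Thus (IV) applies, and $Z(\omega):=\omega-t\langle\tilde m(\omega)\rangle$ satisfies $Z(\omega(z))=z$.

### 4.1 The gap of $\tilde H$

**Lemma 4.1.** *There is a real $\omega_*=\omega(e_N)+O(N^{-1/4})$, at distance at least $c$ from $\operatorname{supp}\tilde\rho$, such that $Z''(\omega_*)=0$ and $Z'(\omega_*)=O(N^{-1/2})$. Put $I_j=\int(y-\omega_*)^{-j}d\tilde\rho(y)$. Then $Z(\omega_*)=e_N+o(N^{-3/4})$, and (4.2) holds with*
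$$\kappa_N=t^{-1}I_4^{-1/4},\qquad\tau_N=\kappa_N^2\,tN^{1/2}Z'(\omega_*).$$

**Proof.** Let $z_0=e_N+iN^{-3/4}$. By (C) and (4.1), $|m_i(z_0)|\asymp1$. The imaginary part of (4.1) reads
$$\Im m_i=|m_i|^2\big(\Im z_0+(S\,\Im m)_i\big).$$
Since $S_{ij}\asymp1/N$, the numbers $h_i=\Im m_i(z_0)/\Im\langle m(z_0)\rangle$ are of order one. They satisfy $|m_i|^2(\tilde Sh)_i\le(1-c)h_i$. Also $\Im m_i(z_0)=O(N^{-1/4})$, by (I) and (D).

Consider the map
$$\Phi_\omega(y)_i=-\frac1{\omega-d_i+(\tilde Sy)_i},$$
whose derivative is $\mathrm{diag}(\Phi_\omega(y)^2)\tilde S$. At $\omega=\omega(z_0)$ it fixes $m(z_0)$, and the derivative there has norm at most $1-c$ for the norm $\max_i|y_i|/h_i$. So $\Phi_\omega$ is a uniform contraction of a ball of fixed radius about $\Re m(z_0)$, for all $\omega$ in a disc of fixed radius about $\Re\omega(z_0)$.

The fixed point is analytic in $\omega$ and real for real $\omega$. It agrees with $\tilde m$ near $\omega(z_0)$, so it continues $\tilde m$ to the disc. Hence $\operatorname{supp}\tilde\rho$ avoids the disc. On the middle half of the real diameter,
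$$Z'''(\sigma)=-6t\int(y-\sigma)^{-4}d\tilde\rho\asymp-1.$$

Suppose that $\rho(e_N)=0$. By (IV), the zeros of $\rho$ correspond to the set $\{Z'\ge0\}$, which is an interval because $Z'$ is concave. By (D) and (I), this interval has length $O(N^{-1/4})$ and may be a single point. Let $\omega_*$ be the point where $Z'$ attains its maximum.

Suppose instead that $\rho(e_N)>0$. Then $Y(\sigma)$ has a positive local minimum of size $O(N^{-1/4})$ at $\sigma_0=\Re\omega(e_N)$. The identity $t\int d\tilde\rho/((y-\sigma)^2+Y^2)=1$ and its derivative at $\sigma_0$ show that $Z'(\sigma_0)$ and $Z''(\sigma_0)$ are $O(Y^2)$. So $Z''$ has a zero $\omega_*=\sigma_0+O(N^{-1/2})$.

In both cases $Z'(\omega_*)=O(N^{-1/2})$. For $\omega=\omega_*+t\kappa_NN^{-1/4}\lambda$ with $\lambda$ bounded, Taylor's formula gives
$$\kappa_NN^{3/4}\big(Z(\omega)-Z(\omega_*)\big)=\tau_N\lambda-\lambda^3+o(1).$$
The curve in (IV) becomes $(\Im\lambda)^2=(3(\Re\lambda)^2-\tau_N)_++o(1)$. In the first case the ends of the gap correspond to $\lambda=\pm\sqrt{\tau_N/3}+o(1)$. In the second case the minimum corresponds to $\Re\lambda=o(1)$. In both cases $Z(\omega_*)=e_N+o(N^{-3/4})$, and (4.2) follows. **Q.E.D.**

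The next argument is the interpolation used for band rigidity in [AEKS].

**Lemma 4.2.** *W.o.p., $\tilde H$ has exactly $n_N$ eigenvalues below $\omega_*$.*

**Proof.** Put $y^*=\tilde m(\omega_*)\in\mathbb R^N$ and
$$H_s=\mathrm{diag}(d-s\tilde Sy^*)+\sqrt{1-s}\,\tilde W,\qquad0\le s\le1.$$
For every $s$, the vector $y^*$ solves the Dyson equation of $H_s$ at $\omega_*$. The derivative of the corresponding map is $B_s=(1-s)\mathrm{diag}(y^{*2})\tilde S$, a uniform contraction. So the solution continues real-analytically to a disc about $\omega_*$, of radius independent of $s$ and $N$.

Its derivative at $\omega_*$ is $(1-B_s)^{-1}y^{*2}$, which has positive entries. It therefore has positive imaginary part just above $\omega_*$, and is the distinguished solution. Thus $\omega_*$ stays at distance at least $c$ from the self-consistent spectrum of $H_s$.

Apply (II) at the points $s\in N^{-1}\mathbb Z\cap[0,1]$, and use $\|H_s-H_{s'}\|\le\|\tilde W\||s-s'|^{1/2}$. It follows that w.o.p. no eigenvalue crosses $\omega_*$ as $s$ runs from $0$ to $1$. Finally $H_1-\omega_*=\mathrm{diag}(1/y_i^*)$, where $y_i^*=m_i(e_N)+o(1)$ and $|y_i^*|\ge c$. **Q.E.D.**

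### 4.2 Conclusion of the proof of Theorem 4.1

Let $H$ be Gaussian. Condition on $\tilde H$, and call its eigenvalues $\nu_j$. By unitary invariance, the eigenvalues of $\kappa_NN^{3/4}(H-Z(\omega_*))$ are distributed as those of (2.1), with
$$v=\kappa_N^2tN^{1/2},\qquad a_j=\frac{N^{1/4}(\nu_j-\omega_*)}{\kappa_Nt},\qquad u=-\kappa_NtN^{3/4}I_1.$$
By (II) and Cauchy's formula, w.o.p. $a_{\min}\ge cN^{1/4}$ and
$$p_j=(\kappa_Nt)^jN^{-j/4}\big(NI_j+O(N^{1/8})\big),\qquad1\le j\le4.$$
We have $1-tI_2=Z'(\omega_*)$, $I_3=0$ and $(\kappa_Nt)^4I_4=1$. So (2.4) holds, and $n=n_N$ by Lemma 4.2. Theorem 2.1 applies along every sequence of such $\tilde H$, which proves the Gaussian case.

The limiting distribution functions are continuous, since the Pearcey process has no fixed atoms. The general case therefore follows by letting $\delta\to0$ in the next proposition, whose proof is in Appendix A. **Q.E.D.**

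**Proposition 4.1.** *Let $H^G$ be the Gaussian matrix with the same first and second moments as $H$. Fix $k$ and $\delta>0$, and put $\ell=\delta N^{-3/4}$. For any indices $i_1,\dots,i_k$ and points $b_l=e_N+O(N^{-3/4})$,*
$$\mathbb P^G(E_{i_l}\le b_l-2\ell\ \ \forall l)-o(1)\le\mathbb P(E_{i_l}\le b_l\ \ \forall l)\le\mathbb P^G(E_{i_l}\le b_l+2\ell\ \ \forall l)+o(1).$$

## A Proof of Proposition 4.1

We use Green function comparison [TV, EYY], with isotropic bounds for the unmatched third moments in the spirit of [KY]. Put
$$\epsilon=\tfrac1{100},\qquad\eta=N^{-3/4-\epsilon},\qquad\eta_0=N^{-3/4+\epsilon},\qquad\chi=N^{-1/4+3\epsilon}.$$
Let $H^\theta=\mathrm{diag}(d_i)+\sqrt{1-\theta}\,W+\sqrt\theta\,W^G$, with $W^G$ independent of $W$, and let $G$ be its resolvent. Hypotheses (A)–(D) hold uniformly in $\theta\in[0,1]$. Throughout, $E=e_N+O(N^{-3/4})$.

**Resolvent bounds.** Let $M_*=\mathrm{diag}\,\Re m(e_N)$. By (I) and (III), w.o.p.
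$$\mathbf x^*(G(E+i\eta_0)-M_*)\mathbf y=O(N^{-1/4+\epsilon}).$$
Write $G_{\mathbf{xy}}=\mathbf x^*G\mathbf y$. The function $s\,\Im G_{\mathbf{xx}}(E+is)$ increases with $s$, and
$$|\partial_sG_{\mathbf{xy}}|\le s^{-1}(\Im G_{\mathbf{xx}}\,\Im G_{\mathbf{yy}})^{1/2}.$$
Integrating downwards from $\eta_0$, we obtain w.o.p.
$$\mathbf x^*\big(G(E\pm is)-M_*\big)\mathbf y=O(\chi),\qquad\eta\le s\le\eta_0.\tag{A.1}$$

**Smoothing.** Let $f(y)=\frac1\pi\big(2\operatorname{arccot}\frac y\eta-\operatorname{arccot}\frac y{2\eta}\big)$, with $\operatorname{arccot}$ taking values in $(0,\pi)$. This function decreases from $1$ to $0$, and $|f(y)-\mathbf 1(y\le0)|\le C\eta^3/|y|^3$. Set
$$\mathcal S(E)=\sum_if(E_i-E)=-\frac1\pi\Im\,\mathrm{Tr}\big[2\log(H^\theta-E-i\eta)-\log(H^\theta-E-2i\eta)\big].$$
W.o.p.,
$$\sum_{|E_i-E|\ge\ell}\frac{\eta^3}{|E_i-E|^3}\le C\frac{\eta^3}{\ell^3}\,\eta_0\,\Im\,\mathrm{Tr}\,G(E+i\eta_0)=O(N^{-\epsilon}).$$
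Hence
$$\mathcal S(E-\ell)-o(1)\le\#\{i:E_i\le E\}\le\mathcal S(E+\ell)+o(1).$$
Let $g:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-\frac23]$ and to $1$ on $[-\frac13,\infty)$. Since the counts are integers, it suffices to prove that
$$\frac d{d\theta}\mathbb EF(H^\theta)=o(1)\quad\text{uniformly in }\theta,\qquad F=\prod_lg\big(\mathcal S(b_l\pm\ell)-i_l\big).$$

**Derivatives of $F$.** Let $V$ be a bounded Hermitian matrix supported on two indices $a,b$. The $p$-th derivative of $\mathcal S$ in the direction $V$ is a linear combination of terms $\Im\,\mathrm{Tr}(GV)^p$. Since $\mathrm{Tr}(M_*V)^p$ is real, (A.1) shows that it is $O(\chi)$. By polarization, all derivatives of $F$ of orders one to four in $(\Re H^\theta_{ab},\Im H^\theta_{ab})$ are $O(\chi)$ w.o.p.

By the resolvent identity, this remains true when the entry is changed by $O(N^{-1/2+\epsilon})$. Exceptional events are negligible in expectation, because $\|G\|\le\eta^{-1}$.

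Apply the cumulant expansion to each entry in $\frac d{d\theta}\mathbb EF$. The second order terms of $W$ and $W^G$ cancel. The fourth order remainders total $O(N^2\cdot N^{-2}\chi)$. The third order terms with $a=b$ total $O(N^{-1/2})$.

**Third order terms with $a<b$.** These form finitely many expressions
$$\mathbb E\Big[\Xi\sum_{a<b}k_{ab}\,\mathcal M_{ab}\Big].$$
Here $\Xi$ is bounded and does not depend on $a,b$, and $k_{ab}=O(N^{-3/2})$ is deterministic. The factor $\mathcal M_{ab}$ is a product of three resolvent entries with indices in $\{a,b\}$.

Each $V$ now exchanges $a$ and $b$, and a trace contains an even number of exchanges. So $\mathcal M_{ab}$ has one or three off-diagonal factors. If it has three, the sum is $O(N^{1/2}\chi^3)$.

If it has one, write each of the two diagonal factors as an entry of $M_*$ plus an error $O(\chi)$. The term containing both errors again contributes $O(N^{1/2}\chi^3)$. In every other term, the random diagonal factor, if present, depends on only one index, say $a$. Summing over $b$ first produces $\vec e_a^{\,*}G\mathbf v_a$ or $\mathbf v_a^*G\vec e_a$, where $\mathbf v_a$ is deterministic, orthogonal to $\vec e_a$, and of norm $O(N^{-1})$. Since $M_*$ is diagonal, this is $O(\chi/N)$ by (A.1). The sum over $a$ is then $O(\chi)$.

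Altogether,
$$\frac d{d\theta}\mathbb EF(H^\theta)=O(\chi+N^{1/2}\chi^3)=O(N^{-1/4+9\epsilon})=o(1).$$
**Q.E.D.**
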